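\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}{Corollary}[introtheorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ee}{\mathbf e}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\Gal}{\operatorname{Gal}(\overline{\bQ}/\bQ)}

\title{On isolated complex Hadamard matrices}
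\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a circulant complex Hadamard matrix of defect zero in every order $n\geq18$. Up to roots of unity, its entries are Galois conjugates of quotients of double-sine values. With the known examples of smaller order, this shows that isolated complex Hadamard matrices exist in every order except $4$. It also answers a question of Bengtsson--Ericsson--Ku\'s--Tadej--\.Zyczkowski: the unistochastic matrices fill a neighborhood of the center of the Birkhoff polytope exactly when $n\ne4$. We compute the defect at a real Galois conjugate, where the linearized equations can be compared with nearest-neighbor difference operators.
\end{abstract}

\maketitle
{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}\label{sec:intro}

A \emph{complex Hadamard matrix} of order $n$ is a matrix $H\in M_n(\bC)$ with
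\begin{equation*}
 |H_{jk}|=1\quad\text{for all }j,k,\qquad\text{and}\qquad HH^*=nI.
\end{equation*}
Multiplying its rows and columns by phases gives a family of such matrices of dimension $2n-1$. The matrix is \emph{isolated} if this family contains every complex Hadamard matrix near $H$. Its \emph{defect} $d(H)$, introduced by W.\ Tadej and K.\ \.Zyczkowski \cite{TZguide,TZdefect}, counts the independent first-order deformations beyond these $2n-1$. A matrix of defect zero is isolated. We give one formula that produces a matrix of defect zero in all orders from $18$ on.

Complex Hadamard matrices describe pairs of mutually unbiased bases, pairs of orthogonal maximal abelian subalgebras of $M_n(\bC)$, and spin-model commuting squares \cite{Haagerup,Nicoara}. A count of parameters and equations suggests that isolated examples should be typical. In composite order, however, the familiar examples are not isolated. The Fourier matrix has defect zero only in prime order \cite{TZdefect}, and every nontrivial tensor product lies in one of Di\c t\u a's continuous families \cite{Dita}. In order $4$ there is no isolated matrix at all \cite{Haagerup}.

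The examples of composite order in the literature were certified one at a time. The smallest is Tao's matrix of order $6$ \cite{Tao,TZguide}. McNulty and Weigert \cite{MW} found examples in several orders $pq<100$, with $p,q$ prime. Others come from the enumeration of Butson matrices \cite{LOS} and from numerical searches. In particular, Bruzda \cite{Bruzda} gave numerical evidence that circulant and block-circulant patterns yield isolated matrices in long ranges of orders. We know of no published proof of existence for infinitely many composite orders.

\subsection{The main theorem}

Let $n\geq18$, let $\varepsilon>1$ satisfy $\varepsilon+\varepsilon^{-1}=n-2$, and put
\begin{equation}\label{eq:parameters}
 \omega_1=1+\varepsilon^{-1},\qquad \omega_2=1+\varepsilon,\qquad
 \delta=\frac1{\varepsilon-1},\qquad v=\frac12+\delta.
\end{equation}
Write $\ee(x)=\exp(2\pi ix)$. Let $S$ be the double sine with periods $\omega_1,\omega_2$, normalized as in Section~\ref{sec:definition}, and define
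\begin{equation}\label{eq:W}
 W(y)=\frac{S(y+v)}{S(y-v)}.
\end{equation}

\begin{introtheorem}[Circulant matrices of defect zero]\label{thm:main}
Let $n\geq18$.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item \textbf{Existence.}
The values of $W$ on $\bZ+\frac12$ are nonzero real algebraic numbers. For every $\sigma\in\Gal$ with $\sigma(\varepsilon)=\varepsilon^{-1}$, the entries
\begin{equation*}
 H_{jk}=\ee\Bigl(\frac{j-k}{2n}\Bigr)\,\sigma\bigl(W(j-k+\tfrac12)\bigr),\qquad 0\leq j,k<n,
\end{equation*}
form a circulant complex Hadamard matrix.
\item \textbf{Rigidity.}
This matrix has defect zero. In particular, it is isolated among all complex Hadamard matrices of order $n$, circulant or not.
\end{enumerate}
\end{introtheorem}

\subsection{The construction}

On the half-integers, the finite Fourier transform of $W$ is a constant multiple of $1/W$ (Lemma~\ref{lem:fourier}). This gives the orthogonality of the rows. We prove the identity by writing the finite sum as the difference of the integrals over two translates of a contour, and evaluating that difference as a hyperbolic hypergeometric integral. This method for finite sums of double-sine values is due to Huang \cite{Huang}, Radchenko--Wheeler \cite{RW}, and Gannon--Schopieray--Yadav \cite{GSY}, who used it to construct fusion categories. Our normalization of the periods and our treatment of separating contours are those of \cite[Section~3 and Appendix~D]{GSY}.

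\subsection{Unimodularity}

The numbers $W(y)$ themselves are far from the unit circle. Their absolute values agree with those of a finite quantum dilogarithm attached to the unit $\varepsilon^2$. (Dilogarithms attached to the square of a unit also give the half-braidings of near-group categories \cite{GRW}.) Radchenko and Wheeler \cite{RW,RWstark} proved that such values are algebraic, and that their conjugates under $\sigma$ have modulus one. This is the only deep arithmetic input, and it is stated as Theorem~\ref{thm:RW}.

\subsection{The defect}

We have no analytic description of the phases $\sigma(W(y))$, and we need none. The defect is determined by the rank of a matrix over a number field, so it can be computed from the real numbers $W(y)$. Cyclic symmetry splits the linearized equations into $2n$ self-adjoint problems. The function $1/W$ is close to a sine, so each problem can be bounded below by a nearest-neighbor quadratic form. Explicit inequalities then leave room only for the trivial solutions.

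\subsection{Unistochastic matrices}

The Birkhoff polytope $\mathcal B_n$ consists of the bistochastic matrices of order $n$. Its center is the van der Waerden matrix $J_n/n$, all of whose entries are $1/n$. A matrix is \emph{unistochastic} if it equals $(|U_{jk}|^2)$ for a unitary matrix $U$. Bengtsson, Ericsson, Ku\'s, Tadej and \.Zyczkowski \cite{BEKTZ} raised the question of which $\mathcal B_n$ contain a ball of unistochastic matrices around the center. Such a ball exists for prime $n$, and they proved that it does not exist for $n=4$.

Matrices of defect zero are already known in all orders below $18$ other than $4$. Combining those examples with Theorem~\ref{thm:main} settles both existence questions.

\begin{introcorollary}[Order four is the only exception]\label{cor:main}
For $n\geq2$, the following are equivalent:
\begin{enumerate}[label=\textup{(\alph*)}]
\item there is a complex Hadamard matrix of order $n$ and defect zero;
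\item there is an isolated complex Hadamard matrix of order $n$;
\item the unistochastic matrices contain a neighborhood of $J_n/n$ in $\mathcal B_n$;
\item $n\ne4$.
\end{enumerate}
\end{introcorollary}

\subsection{Organization}

Section~\ref{sec:defect} puts the defect in a form compatible with Galois conjugation. Section~\ref{sec:construction} constructs the matrices, and Section~\ref{sec:vanishing} computes their defect. Section~\ref{sec:consequences} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. The contour argument and the estimates for the double sine are in Appendix~\ref{app:analytic}.

\section{Inverse-orthogonal matrices and the defect equations}\label{sec:defect}

Galois automorphisms need not commute with complex conjugation. We therefore replace conjugates of entries by reciprocals. A matrix $A\in M_n(\bC)$ with nonzero entries is \emph{inverse-orthogonal} if
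\begin{equation*}
 \sum_k\frac{A_{jk}}{A_{lk}}=0\qquad(j\ne l).
\end{equation*}
The complex Hadamard matrices are the inverse-orthogonal matrices with unimodular entries.

\begin{definition}[Defect]\label{def:defect}
For an inverse-orthogonal matrix $A$, let $\D(A)$ be the space of $R\in M_n(\bC)$ satisfying
\begin{equation}\label{eq:defect}
 \sum_k\frac{A_{jk}}{A_{lk}}\,(R_{jk}-R_{lk})=0\qquad\text{for all }j,l.
\end{equation}
The \emph{defect} of $A$ is $d(A)=\dim_{\bC}\D(A)-(2n-1)$.
\end{definition}

The matrices $R_{jk}=\alpha_j+\beta_k$ solve \eqref{eq:defect}, so $d(A)\geq0$. Rescaling the rows and columns of $A$ preserves inverse-orthogonality and does not change $\D(A)$. If $A$ has algebraic entries and $\sigma\in\Gal$, then $\sigma(A)$ is inverse-orthogonal and
\begin{equation}\label{eq:galois-defect}
 d(\sigma(A))=d(A),
\end{equation}
because $\sigma$ preserves the rank of the system \eqref{eq:defect}.

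For a complex Hadamard matrix $H$, conjugating the equation for $(j,l)$ gives the equation for $(l,j)$ applied to $\overline R$, up to sign. Thus $\D(H)$ is spanned by its real elements, and Definition~\ref{def:defect} agrees with that of \cite{TZguide,TZdefect}. We include the short proof of the following fact from those papers.

\begin{proposition}[Defect-zero criterion]\label{prop:criterion}
If a complex Hadamard matrix $H$ of order $n$ has defect zero, then $H$ is isolated, and the unistochastic matrices contain a neighborhood of $J_n/n$ in $\mathcal B_n$.
\end{proposition}

\begin{proof}
The map $\mu(U)=(|U_{jk}|^2)$ sends $U(n)$ to the affine span of $\mathcal B_n$, which has dimension $(n-1)^2$. Put $U=H/\sqrt n$. A tangent vector $X$ at $U$ is killed by $d\mu$ exactly when $X_{jk}=iR_{jk}U_{jk}$ with $R$ real. For $X$ of this form, the tangency condition $XU^*+UX^*=0$ is \eqref{eq:defect}. Hence $d\mu$ has rank $n^2-(2n-1)=(n-1)^2$, and $\mu$ is a submersion at $U$.

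The image of $\mu$ therefore contains a neighborhood of $\mu(U)=J_n/n$. Near $U$, the fiber is a manifold of dimension $2n-1$. It contains the orbit of $U$ under row and column phases, which has the same dimension, so the two agree near $U$.
\end{proof}

\section{A double-sine matrix of order \texorpdfstring{$n$}{n}}\label{sec:construction}

In this section we construct a real inverse-orthogonal matrix and show that it has a unimodular Galois conjugate. Until the end of Section~\ref{sec:vanishing}, and in the appendix, we assume $n\geq18$.

\subsection{Construction}\label{sec:definition}

The parameters \eqref{eq:parameters} satisfy
\begin{equation}\label{eq:parameter-identities}
 \omega_1+\omega_2=\omega_1\omega_2=n,\qquad \omega_2=\varepsilon\omega_1,\qquad
 \frac{2v}{\omega_1}=1+\delta,\qquad \frac{2v}{\omega_2}=\delta.
\end{equation}
In particular, for every $y$,
\begin{equation}\label{eq:half-integer}
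 \frac{y+v}{\omega_1}+\frac{y-v}{\omega_2}=y+\frac12,\qquad
 \frac{y-v}{\omega_1}+\frac{y+v}{\omega_2}=y-\frac12.
\end{equation}

We use the double sine $S(z)=S(z\mid\omega_1,\omega_2)$ in the convention of \cite{KK}. For $0<\Re z<\omega_1+\omega_2$ it is given by
\begin{equation}\label{eq:S-integral}
 \log S(z)=\int_0^\infty\left(
 \frac{\sinh\bigl((2z-\omega_1-\omega_2)t\bigr)}{2\sinh(\omega_1t)\sinh(\omega_2t)}
 -\frac{2z-\omega_1-\omega_2}{2\omega_1\omega_2t}\right)\frac{dt}t.
\end{equation}
It extends meromorphically to $\bC$ and is real on the real axis. Its zeros form the set $-\Lambda$ and its poles the set $n+\Lambda$, where $\Lambda=\bZ_{\geq0}\omega_1+\bZ_{\geq0}\omega_2$. It satisfies
\begin{equation}\label{eq:S-shifts}
 S(z+\omega_1)=\frac{S(z)}{2\sin(\pi z/\omega_2)},\qquad
 S(z+\omega_2)=\frac{S(z)}{2\sin(\pi z/\omega_1)},\qquad
 S(z)S(n-z)=1;
\end{equation}
see \cite{KK,Ruijsenaars}. Combining these gives
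\begin{equation}\label{eq:S-n}
 \frac{S(z)}{S(z+n)}=S(z)S(-z)=-4\sin\frac{\pi z}{\omega_1}\sin\frac{\pi z}{\omega_2}.
\end{equation}

Let $W$ be as in \eqref{eq:W}, and put
\begin{equation}\label{eq:A}
 Y=\bZ+\tfrac12,\qquad V=\frac1W,\qquad c=-\frac{\sqrt n}{S(\omega_1-2v)},\qquad
 A_{jk}=W(j-k+\tfrac12)\quad(0\leq j,k<n).
\end{equation}
The constant $c$ is finite and nonzero, since $\omega_1-2v=-\delta\omega_1$ lies in $(-\omega_1,0)$.

\subsection{Basic identities}

\begin{lemma}[Symmetries]\label{lem:symmetries}
For $y\in Y$, the number $W(y)$ is real, finite and nonzero, and
\begin{equation*}
 W(n-y)=W(y),\qquad W(y+n)=W(-y)=-W(y).
\end{equation*}
\end{lemma}

\begin{proof}
The zeros and poles of $S$ lie in $\bZ[\varepsilon]$. The number $\delta$ has norm $1/(4-n)$, so it is not an algebraic integer. Hence $y\pm v\in\bZ\pm\delta$ is neither a zero nor a pole.

The reflection formula gives $W(n-y)=W(y)$. By \eqref{eq:S-n},
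\begin{equation}\label{eq:W-shift}
 \frac{W(z+n)}{W(z)}=
 \frac{\sin(\pi(z-v)/\omega_1)\,\sin(\pi(z-v)/\omega_2)}
      {\sin(\pi(z+v)/\omega_1)\,\sin(\pi(z+v)/\omega_2)}.
\end{equation}
At $z=y\in Y$, the relations \eqref{eq:half-integer} pair each sine in the numerator with one in the denominator. The two quotients are $(-1)^{y+1/2}$ and $(-1)^{y+3/2}$, so $W(y+n)=-W(y)$. Oddness follows from the other two identities.
\end{proof}

A sum with no stated range is taken over representatives modulo $n$. In every such sum the summand has period $n$. For a function $\phi$ on $Y$, write
\begin{equation*}
 \widehat\phi(\xi)=\sum_y\phi(y)\,\ee(\xi y/n)
\end{equation*}
for those $\xi$ that make the summand periodic.

\begin{lemma}[Finite Fourier transform]\label{lem:fourier}
For every $\xi\in Y$, we have $\widehat W(\xi)=-ic\,V(\xi)$.
\end{lemma}

The proof is in Appendix~\ref{app:fourier}. By this lemma, Fourier inversion, and oddness,
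\begin{equation}\label{eq:expansions}
 V(y)=\frac ic\sum_{\xi}W(\xi)\,\ee(\xi y/n),\qquad
 W(y)=\frac{ic}n\sum_{\xi}V(\xi)\,\ee(\xi y/n)\qquad(y\in Y),
\end{equation}
where $\xi$ runs over $Y$ modulo $n$.

\begin{proposition}\label{prop:orthogonal}
The real matrix $A$ is inverse-orthogonal.
\end{proposition}

\begin{proof}
Put $t=j-l$. By \eqref{eq:expansions} and Lemma~\ref{lem:fourier},
\begin{equation*}
 \sum_k\frac{A_{jk}}{A_{lk}}=\sum_yW(y)V(y-t)
 =\frac ic\sum_\xi W(\xi)\widehat W(\xi)\,\ee(-\xi t/n)=\sum_\xi\ee(-\xi t/n).
\end{equation*}
This vanishes unless $n$ divides $t$.
\end{proof}

\subsection{Galois conjugation}

Let $\gamma\in\mathrm{SL}_2(\bZ)$ have trace greater than $2$ and lower-left entry $\gamma_{21}>0$. Let $\tau_\gamma$ be its larger fixed point, and put $\varepsilon_\gamma=\gamma_{21}\tau_\gamma+\gamma_{22}$. For $u_1\in\bZ$, the quotient of $q$-Pochhammer symbols
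\begin{equation*}
 \Phi_{\gamma,u_1}(z;\tau)=
 \frac{\bigl(\ee(z+u_1\tau);\ee(\tau)\bigr)_\infty}
      {\bigl(\ee\bigl(z/(\gamma_{21}\tau+\gamma_{22})\bigr);\ee(\gamma\tau)\bigr)_\infty},
 \qquad\Im\tau>0,
\end{equation*}
continues meromorphically to all $\tau$ with $\gamma_{21}\tau+\gamma_{22}\notin(-\infty,0]$.

\begin{theorem}[Radchenko--Wheeler]\label{thm:RW}
Suppose that $z\notin\bZ\tau_\gamma+\bZ$ and $(\varepsilon_\gamma^{-1}-1)z=u_1\tau_\gamma+u_2$, with $u_1,u_2\in\bZ$. Then $F=\Phi_{\gamma,u_1}(z;\tau_\gamma)$ is algebraic, and $|\sigma(F)|=1$ for every $\sigma\in\Gal$ with $\sigma(\varepsilon_\gamma)=\varepsilon_\gamma^{-1}$.
\end{theorem}

Up to a root of unity, $F$ is the value of the finite quantum dilogarithm $F_\gamma$ at the nonzero class of $(u_1,u_2)$; see \cite[equation~(2)]{RW} and \cite[Section~2]{AFK}. Its algebraicity is proved in \cite{RW}. The statement on absolute values follows from the rank-one Stark conjecture for real quadratic fields, proved in \cite{RWstark}. It is recorded in this form in \cite[Section~1.2]{GRW}.

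\begin{proposition}\label{prop:unimodular}
For $y\in Y$, the number $W(y)$ is algebraic, and $|\sigma(W(y))|=1$ whenever $\sigma(\varepsilon)=\varepsilon^{-1}$.
\end{proposition}

\begin{proof}
Take $\gamma_0=\left(\begin{smallmatrix}n-2&-1\\1&0\end{smallmatrix}\right)$ and $\gamma=\gamma_0^2$. Then $\tau_\gamma=\varepsilon$ and $\varepsilon_\gamma=\varepsilon^2$. Write
\begin{equation*}
 P(z;\tau)=\Phi_{\gamma_0,0}(z;\tau)=\frac{(\ee(z);\ee(\tau))_\infty}{(\ee(z/\tau);\ee(-1/\tau))_\infty}.
\end{equation*}
We have $\gamma_{21}\tau+\gamma_{22}=\tau\cdot\gamma_0\tau$ and $\ee(\gamma_0\tau)=\ee(-1/\tau)$, so
\begin{equation}\label{eq:cocycle}
 \Phi_{\gamma,u_1}(z;\tau)=P(z+u_1\tau;\tau)\,P(z/\tau;\gamma_0\tau).
\end{equation}
By Shintani's product formula \cite{Shintani,Narukawa}, $P(z;\varepsilon)$ equals $S(z+1\mid1,\varepsilon)$ times $\ee(B(z))$ for a real quadratic polynomial $B$. The double sine is unchanged when its argument and periods are scaled together. Thus
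\begin{equation}\label{eq:P-S}
 |P(z;\varepsilon)|=|S(\omega_1(z+1))|\qquad(z\in\mathbb R).
\end{equation}

Write $y=j+\frac12$, and put $z_1=(y+v)/\omega_1-1$ and $z_2=(n-y+v)/\omega_1-1$. The relations \eqref{eq:half-integer} give
\begin{equation*}
 \varepsilon z_2=z_1+(n-2-j)\varepsilon,\qquad \varepsilon^{-1}z_2=z_1+1-j.
\end{equation*}
So $z=\varepsilon z_2$ satisfies $(\varepsilon^{-2}-1)z=u_1\varepsilon+u_2$ with $(u_1,u_2)=(j+2-n,\,1-j)$. It does not belong to $\bZ[\varepsilon]$, because $y+v$ does not. Hence Theorem~\ref{thm:RW} applies. By \eqref{eq:cocycle}, its number $F$ equals $P(z_1;\varepsilon)P(z_2;\varepsilon)$, and \eqref{eq:P-S} gives
\begin{equation*}
 |F|=|S(y+v)S(n-y+v)|=|W(y)|.
\end{equation*}
Therefore $W(y)^2=F\overline F$ is algebraic. The automorphism $x\mapsto\sigma(\overline x)$ also inverts $\varepsilon$, so $|\sigma(F)|=|\sigma(\overline F)|=1$.
\end{proof}

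\section{Vanishing of the defect}\label{sec:vanishing}

This section concerns only the real matrix $A$ of \eqref{eq:A}, and it does not use Theorem~\ref{thm:RW}.

\begin{theorem}\label{thm:real-defect}
The matrix $A$ has defect zero.
\end{theorem}

We first express $\dim\D(A)$ in terms of the radicals of certain Hermitian forms. We then find, for each form, a subspace of codimension at most two on which it is positive definite.

\subsection{Separation of variables}

For an integer $0\leq\kappa\leq n$, put $h=\kappa/2$ and
\begin{equation*}
 X_\kappa=\bZ+h+\tfrac12,\qquad
 \mathcal F_\kappa=\{\phi:Y\to\bC\mid\phi(y+n)=(-1)^{\kappa+1}\phi(y)\}.
\end{equation*}
The Fourier transform maps $\mathcal F_\kappa$ bijectively onto the functions $g$ on $X_\kappa$ with $g(\eta+n)=-g(\eta)$. It preserves parity and multiplies inner products by $n$. The function
\begin{equation*}
 m_\kappa(\eta)=W(\eta+h)W(\eta-h)\qquad(\eta\in X_\kappa)
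\end{equation*}
is real and even, and has period $n$. Let $\nu_\kappa$ be the dimension of the space of \emph{odd} functions $\phi\in\mathcal F_\kappa$ satisfying
\begin{equation}\label{eq:sector}
 \widehat{V^2\phi}=\frac n{c^2}\,m_\kappa\,\widehat\phi\qquad\text{on }X_\kappa.
\end{equation}

\begin{proposition}\label{prop:separation}
We have $\dim\D(A)=\nu_0+\nu_n+2\sum_{\kappa=1}^{n-1}\nu_\kappa$.
\end{proposition}

\begin{proof}
Use the formula for $A_{jk}$ for all integers $j,k$, and extend $R$ periodically in both indices. By Lemma~\ref{lem:symmetries}, the system \eqref{eq:defect} is then invariant under adding $1$ to all indices. So $\D(A)$ is the direct sum, over $0\leq\kappa<n$, of its subspaces of matrices
\begin{equation*}
 R_{jk}=\ee(\kappa j/n)\,r(j-k+\tfrac12),
\end{equation*}
where $r:Y\to\bC$ has period $n$. With $t=j-l$, the equations for such a matrix are
\begin{equation*}
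 \ee(\kappa t/n)\sum_y(Wr)(y)\,V(y-t)=\sum_y(Vr)(y)\,W(y+t)\qquad(t\in\bZ).
\end{equation*}
Expand $V(y-t)$ and $W(y+t)$ by \eqref{eq:expansions}, and compare the coefficients of $\ee((\kappa-\xi)t/n)$. This gives the equivalent system
\begin{equation*}
 W(\xi)\,\widehat{Wr}(\xi)=\frac{c^2}n\,V(\kappa-\xi)\,\widehat{Vr}(\kappa-\xi)\qquad(\xi\in Y).
\end{equation*}
Put $\phi(y)=W(y)r(y)\ee(hy/n)$, which is an arbitrary element of $\mathcal F_\kappa$, and put $\xi=h+\eta$. Since $W$ is odd, the system becomes
\begin{equation}\label{eq:both-parities}
 \widehat{V^2\phi}(-\eta)=-\frac n{c^2}\,m_\kappa(\eta)\,\widehat\phi(\eta)\qquad(\eta\in X_\kappa).
\end{equation}

Both $V^2$ and $m_\kappa$ are even, so the odd and even parts of a solution are solutions. For odd $\phi$, equation \eqref{eq:both-parities} is \eqref{eq:sector}. Multiplication by $\ee(y/2)$ maps the even functions in $\mathcal F_\kappa$ bijectively onto the odd functions in $\mathcal F_{n-\kappa}$, and it translates Fourier transforms by $n/2$. Lemma~\ref{lem:symmetries} gives $m_\kappa(\eta+n/2)=-m_{n-\kappa}(\eta)$. Thus the even solutions of \eqref{eq:both-parities} correspond to the odd solutions of \eqref{eq:sector} for $n-\kappa$. The $\kappa$th summand of $\D(A)$ therefore has dimension $\nu_\kappa+\nu_{n-\kappa}$.
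\end{proof}

Let $\mathcal G_\kappa$ be the space of odd functions $g$ on $X_\kappa$ with $g(\eta+n)=-g(\eta)$. Such a function satisfies $g(n-\eta)=g(\eta)$, and it is freely determined by its values on
\begin{equation*}
 X_\kappa^+=X_\kappa\cap(0,n/2].
\end{equation*}
Writing $g=\widehat\phi$, define a Hermitian form on $\mathcal G_\kappa$ by
\begin{equation}\label{eq:T}
 T_\kappa(g)=n\sum_yV(y)^2|\phi(y)|^2-\frac n{c^2}\sum_\eta m_\kappa(\eta)|g(\eta)|^2.
\end{equation}
By Parseval's identity, it is the form of the self-adjoint operator $g\mapsto\widehat{V^2\phi}-nc^{-2}m_\kappa g$ on $\mathcal G_\kappa$. Hence $\nu_\kappa$ is the dimension of the radical of $T_\kappa$.

\subsection{Sizes and signs}

Put
\begin{equation*}
 s(x)=\sin(\pi x/n),\qquad\theta=0.945.
\end{equation*}

\begin{lemma}[Estimates]\label{lem:estimates}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $y\in Y$ and $\frac32\leq y\leq n-\frac32$, then
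\begin{equation*}
 2\theta\min\{s(y-\tfrac12),s(y+\tfrac12)\}\leq V(y)\leq2.1.
\end{equation*}
\item We have $c\geq n(n-2.8)/(2\pi)$.
\item We have $c/2\leq-W(\frac12)\leq c$.
\end{enumerate}
\end{lemma}

This is proved in Appendix~\ref{app:estimates}. In particular, $W$ is positive on $Y\cap(0,n)$ except at $\frac12$ and $n-\frac12$, where it is negative. For $\eta\in X_\kappa^+$ it follows that
\begin{equation}\label{eq:signs}
 m_\kappa(\eta)<0\quad\text{if }\eta\leq h-\tfrac32,\qquad
 m_\kappa(\eta)>0\quad\text{if }\eta\geq h+\tfrac32.
\end{equation}
The two remaining values are
\begin{equation}\label{eq:special-values}
 m_\kappa(h-\tfrac12)=-W(\tfrac12)W(\kappa-\tfrac12),\qquad
 m_\kappa(h+\tfrac12)=W(\tfrac12)W(\kappa+\tfrac12).
\end{equation}
Since $n\geq18$, we also have
\begin{equation}\label{eq:sine-bounds}
 s(1)\geq0.99\,\pi/n,\qquad s(3)\geq9/n,\qquad 1+2\cos(2\pi/n)>2.87.
\end{equation}

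\subsection{Comparison with a nearest-neighbor form}

For $g\in\mathcal G_\kappa$, put $f=g/s$ wherever $s\ne0$. Define
\begin{equation*}
 E(g)=\sum_{\eta,\,\eta+1\in X_\kappa^+}s(\eta)s(\eta+1)\,|f(\eta+1)-f(\eta)|^2,\qquad
 b=\frac{2n}{\theta^2c^2}.
\end{equation*}
A primed sum runs over $X_\kappa^+$, or over the indicated part of it, and gives weight $\frac12$ to the point $n/2$ if that point occurs.

\begin{lemma}[Comparison]\label{lem:comparison}
For every nonzero $g\in\mathcal G_\kappa$,
\begin{equation*}
 \theta^{-2}\,T_\kappa(g)>E(g)-b\sideset{}{'}\sum_\eta m_\kappa(\eta)|g(\eta)|^2.
\end{equation*}
\end{lemma}

\begin{proof}
We claim that, for all $y\in Y$,
\begin{equation}\label{eq:minorant}
 V(y)^2>2\theta^2s(y-\tfrac12)s(y+\tfrac12)
 =\frac{\theta^2}2\Bigl(2\cos\frac\pi n-2\cos\frac{2\pi y}n\Bigr).
\end{equation}
Both sides have period $n$, and the right side vanishes at $y=\pm\frac12$. For $\frac32\leq y\leq n-\frac32$, the larger of the two sines is less than twice the smaller. So Lemma~\ref{lem:estimates}(i) proves the claim.

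The Fourier transform turns multiplication by $2\cos(\pi/n)-2\cos(2\pi y/n)$ into the operator
\begin{equation*}
 (Lg)(\eta)=2\cos(\pi/n)\,g(\eta)-g(\eta+1)-g(\eta-1).
\end{equation*}
By \eqref{eq:minorant}, the first term in \eqref{eq:T} exceeds $\frac12\theta^2\sum_\eta\overline{g(\eta)}(Lg)(\eta)$. Since $Ls=0$, substitution of $g=sf$ gives
\begin{equation*}
 \sum_\eta\overline{g(\eta)}(Lg)(\eta)=\sum_{0<\eta<n-1}s(\eta)s(\eta+1)\,|f(\eta+1)-f(\eta)|^2.
\end{equation*}
There is no boundary term: if $X_\kappa=\bZ$ then $g(0)=0$, and otherwise $f(-\frac12)=f(\frac12)$.

The functions $f$, $s$ and $m_\kappa$ are invariant under $\eta\mapsto n-\eta$. Thus the last sum is $2E(g)$, and the second sum in \eqref{eq:T} is twice the primed sum.
\end{proof}

For $0\leq\kappa\leq n-3$, we cut $X_\kappa^+$ at the point
\begin{equation*}
 a=\begin{cases}3/2,&\kappa=0,\\2,&\kappa=1,\\h+1/2,&2\leq\kappa\leq n-3.\end{cases}
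\end{equation*}
In each case $a\geq h+\frac12$ and $3\leq2a\leq n-2$. Write $E=E_-+E_+$, where $E_+$ consists of the terms with $\eta\geq a$.

\begin{lemma}[Above the cut]\label{lem:above}
If $0\leq\kappa\leq n-3$ and $g(a)=0$, then
\begin{equation*}
 b\sideset{}{'}\sum_{\eta>a}m_\kappa(\eta)|g(\eta)|^2\leq E_+(g).
\end{equation*}
\end{lemma}

\begin{proof}
Let $\eta\in X_\kappa^+$ with $\eta>a$. The Cauchy--Schwarz inequality and a telescoping sum of cotangents give
\begin{equation}\label{eq:green}
 |g(\eta)|^2\leq s(\eta)^2E_+(g)\sum_{\substack{x\in X_\kappa\\a\leq x<\eta}}\frac1{s(x)s(x+1)}
 =\frac{s(\eta)s(\eta-a)}{s(1)s(a)}\,E_+(g).
\end{equation}
We next show that
\begin{equation}\label{eq:term}
 0<m_\kappa(\eta)\,s(\eta)s(\eta-a)\leq\frac1{4\theta^2\cos(\pi a/n)}.
\end{equation}
Positivity is \eqref{eq:signs}. We have $\frac32\leq\eta-h\leq n/2$ and $\eta+h\leq n-\frac32$, so Lemma~\ref{lem:estimates}(i) applies at $\eta\pm h$.

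Suppose that $\kappa\geq1$, so that $0\leq h\pm\frac12\leq a$. Since $\eta\leq n/2$, the addition formula gives $s(\eta+x)\geq s(\eta)\cos(\pi a/n)$ for $0\leq x\leq a$. Hence
\begin{equation*}
 V(\eta+h)\geq2\theta\,s(\eta)\cos(\pi a/n),\qquad
 V(\eta-h)\geq2\theta\,s(\eta-h-\tfrac12)\geq2\theta\,s(\eta-a).
\end{equation*}
If $\kappa=0$, we use instead
\begin{equation*}
 V(\eta)^2\geq4\theta^2s(\eta-\tfrac12)^2\geq4\theta^2s(\eta)s(\eta-1)\geq4\theta^2s(\eta)s(\eta-a).
\end{equation*}
This proves \eqref{eq:term} in both cases.

The points $\eta>a$ have total weight $(n-2a-1)/2$. By \eqref{eq:green} and \eqref{eq:term}, the left side of the assertion is at most $\Theta E_+(g)$, where
\begin{equation*}
 \Theta=\frac{n}{2\theta^4c^2s(1)}\cdot\frac{n-2a-1}{s(2a)}.
\end{equation*}
The second factor is at most $(n-4)/s(3)$. Indeed, $s(2a)\geq s(3)$ for $3\leq2a\leq n-3$, and for $2a=n-2$ that factor is $1/s(2)$. Lemma~\ref{lem:estimates}(ii) and \eqref{eq:sine-bounds} now give
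\begin{equation*}
 \Theta\leq\frac{2\pi}{9\cdot0.99\,\theta^4}\cdot\frac{n(n-4)}{(n-2.8)^2}
 <0.885\Bigl(1+\frac{1.6}{n-2.8}\Bigr)<0.98.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}[Below the cut]\label{lem:below}
If $1\leq\kappa\leq n-3$ and $g(a)=0$, then
\begin{equation*}
 b\sideset{}{'}\sum_{\eta<a}m_\kappa(\eta)|g(\eta)|^2\leq E_-(g).
\end{equation*}
\end{lemma}

\begin{proof}
For $\kappa=1$, the only point below the cut is $\eta=1$, and $m_1(1)<0$ by \eqref{eq:special-values}.

Let $\kappa\geq2$. By \eqref{eq:signs}, only the point $a-1=h-\frac12$ can contribute a positive term. Since $f(a)=0$, the last term of $E_-(g)$ is $|g(a-1)|^2s(a)/s(a-1)$. It therefore suffices to prove that $b\,m_\kappa(a-1)\,s(a-1)/s(a)\leq1$. Put
\begin{equation*}
 \rho=\frac{s(1)}{\min\{s(\kappa-1),s(\kappa)\}}\cdot\frac{s(a-1)}{s(a)}.
\end{equation*}
By \eqref{eq:special-values}, Lemma~\ref{lem:estimates} and \eqref{eq:sine-bounds},
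\begin{equation*}
 b\,m_\kappa(a-1)\frac{s(a-1)}{s(a)}\leq\frac{n\rho}{\theta^3c\,s(1)}
 \leq\frac{2\rho}{0.99\,\theta^3}\cdot\frac n{n-2.8}<2.84\,\rho.
\end{equation*}
For $\kappa=2$ we have $\rho^{-1}=1+2\cos(\pi/n)$, and for $\kappa=3$ we have $\rho^{-1}=2+2\cos(2\pi/n)$. For $4\leq\kappa\leq n-3$ we have $\rho^{-1}\geq s(3)/s(1)=1+2\cos(2\pi/n)$. In every case $\rho^{-1}>2.87$.
\end{proof}

\subsection{Counting the solutions}

\begin{proposition}[Positive subspaces]\label{prop:positive}
The form $T_\kappa$ is positive definite on the subspace of functions in $\mathcal G_\kappa$ that vanish on the following set $Z_\kappa\subset X_\kappa^+$.
\begin{center}
\begin{tabular}{cccccc}
\toprule
$\kappa$ & $0$ & $1,\ldots,n-3$ & $n-2$ & $n-1$ & $n$\\
\midrule
$Z_\kappa$ & $\{\frac12,\frac32\}$ & $\{a\}$ & $\{\frac{n-3}2\}$ & $\{\frac n2-1,\frac n2\}$ & $\varnothing$\\
\bottomrule
\end{tabular}
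\end{center}
\end{proposition}

\begin{proof}
We show that the right side in Lemma~\ref{lem:comparison} is nonnegative on this subspace. For $1\leq\kappa\leq n-3$, add the inequalities of Lemmas~\ref{lem:above} and~\ref{lem:below}. For $\kappa=0$, the function vanishes at all points $\eta\leq a$ of $X_0^+$, so Lemma~\ref{lem:above} suffices.

For $\kappa\geq n-2$, we check that $m_\kappa<0$ on $X_\kappa^+\setminus Z_\kappa$. By \eqref{eq:signs}, this holds at the points $\eta\leq h-\frac32$. If $\kappa=n-1$, there are no other points. If $\kappa=n-2$ or $\kappa=n$, the only other point is $(n-1)/2$, and \eqref{eq:special-values} gives
\begin{equation*}
 m_{n-2}\bigl(\tfrac{n-1}2\bigr)=W(\tfrac12)W(\tfrac32)<0,\qquad
 m_n\bigl(\tfrac{n-1}2\bigr)=-W(\tfrac12)^2<0.\qedhere
\end{equation*}
\end{proof}

In the two cases with $|Z_\kappa|=2$, a negative direction accounts for one of the two dimensions.

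\begin{lemma}[Negative directions]\label{lem:negative}
Each of $T_0$ and $T_{n-1}$ takes a negative value.
\end{lemma}

\begin{proof}
In both cases $h+\frac12\in X_\kappa^+$, and $m_\kappa(h+\frac12)=W(\frac12)^2\geq c^2/4$. Choose a nonzero $g\in\mathcal G_\kappa$ that vanishes at all other points of $X_\kappa^+$. Lemma~\ref{lem:estimates} gives $|V|\leq2.1$ on all of $Y$, since $|V(\pm\frac12)|\leq2/c$. Therefore
\begin{equation*}
 T_\kappa(g)\leq\Bigl(2.1^2-\frac n4\Bigr)\sum_\eta|g(\eta)|^2<0.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real-defect}]
A subspace on which $T_\kappa\leq0$ meets the subspace of Proposition~\ref{prop:positive} only in zero, so it has dimension at most $|Z_\kappa|$. Applied to the radical, this gives $\nu_n=0$ and $\nu_\kappa\leq1$ for $1\leq\kappa\leq n-2$. For $\kappa\in\{0,n-1\}$, apply it to the span of the radical and the vector from Lemma~\ref{lem:negative}. This gives $\nu_\kappa+1\leq2$.

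Proposition~\ref{prop:separation} now yields $\dim\D(A)\leq1+2(n-1)=2n-1$. Since the defect is nonnegative, it is zero.
\end{proof}

\section{Isolated matrices and the unistochastic ball}\label{sec:consequences}

We now return to the unimodular conjugate.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:symmetries} and Proposition~\ref{prop:unimodular}, the values of $W$ on $Y$ are nonzero real algebraic numbers, and $\sigma(A)$ has unimodular entries. Proposition~\ref{prop:orthogonal} shows that $\sigma(A)$ is inverse-orthogonal, so it is a complex Hadamard matrix. Its defect is zero by Theorem~\ref{thm:real-defect} and \eqref{eq:galois-defect}.

The matrix $H$ differs from $\sigma(A)$ by row and column phases, so it is also a complex Hadamard matrix of defect zero. Both factors in the formula for $H_{jk}$ change sign when $j-k$ increases by $n$. Hence $H$ is circulant. It is isolated by Proposition~\ref{prop:criterion}.
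\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Proposition~\ref{prop:criterion} shows that (a) implies (b) and (c). Both fail for $n=4$. Every complex Hadamard matrix of that order is equivalent to a member of the one-parameter family through the Fourier matrix \cite{Haagerup}, and there is no unistochastic ball \cite{BEKTZ}.

It remains to prove (a) for $n\ne4$. Theorem~\ref{thm:main} covers $n\geq18$, and the Fourier matrix covers prime $n$ \cite{TZdefect}. This leaves the orders
\begin{equation*}
 6,\ 8,\ 9,\ 10,\ 12,\ 14,\ 15,\ 16.
\end{equation*}
A matrix of defect zero in each of these orders is listed in the catalogue \cite{Catalogue}; see also \cite{TZguide,MW,LOS,Bruzda}.
\end{proof}

\begin{remark}[Small orders]
The eight examples quoted at the end of the proof rest on rank computations in the cited sources, which we have not repeated. Theorem~\ref{thm:main} does not depend on them, and its proof uses no machine computation. The threshold $18$ comes from the inequalities in Section~\ref{sec:vanishing}. We do not claim that it is optimal for this family.
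\end{remark}

\appendix

\section{The contour integral and the estimates}\label{app:analytic}

Here we prove Lemmas~\ref{lem:fourier} and~\ref{lem:estimates}, keeping the notation of Sections~\ref{sec:construction} and~\ref{sec:vanishing}.

\subsection{Two classical formulas}

The asymptotics of the double sine \cite{Ruijsenaars} give
\begin{equation}\label{eq:asymptotics}
 |S(x+it)|\asymp\exp\Bigl(\frac{\pi(n-2x)|t|}{2n}\Bigr)\qquad(|t|\to\infty),
\end{equation}
uniformly for real $x$ in bounded intervals.

We also use the hyperbolic analogue of Ramanujan's integral \cite{FKV}; see also \cite[Appendix~A]{BT}. Since $\omega_1+\omega_2=\omega_1\omega_2=n$, it reads
\begin{equation}\label{eq:ramanujan}
 \int_C\frac{\ee(uz/n)\,dz}{S(\alpha+z)S(\alpha-z)}
 =\frac{i\sqrt n}{S(2\alpha)\,S(\frac n2-\alpha+u)\,S(\frac n2-\alpha-u)}.
\end{equation}
Here $u$ is real. For $0<\alpha<n/2-|u|$, the contour $C$ is the imaginary axis, oriented upward. By \eqref{eq:asymptotics} and analytic continuation, the formula holds whenever $\Re\alpha<n/2-|u|$ and $2\alpha\notin-\Lambda$. The contour must then be deformed, within a bounded region, so that $-\alpha-\Lambda$ lies on its left and $\alpha+\Lambda$ on its right.

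\subsection{The finite Fourier transform}\label{app:fourier}

\begin{proof}[Proof of Lemma~\ref{lem:fourier}]
Both sides change sign under $\xi\mapsto\xi+n$, so assume $0<\xi<n$. Put
\begin{equation*}
 G(z)=W(z)\,\ee(\xi z/n).
\end{equation*}
On $Y$ this function has period $n$. Its poles lie in $(v-\Lambda)\cup(n-v+\Lambda)$.

\smallskip\noindent\emph{The sum as an integral.}
Since $\omega_1<2v<2\omega_1<\omega_2$, we have $2v\notin\Lambda$. Thus $v-\Lambda$ and $-v+\Lambda$ are disjoint. Choose a contour $C$ for \eqref{eq:ramanujan} with $\alpha=-v$ that also avoids $Y$. By \eqref{eq:asymptotics}, the function $G(z)/(1+\ee(z))$ decays exponentially at both ends of every vertical strip. We apply the residue theorem to it on $(C+n)-C$.

Let $\ell(z)$ be $1$ if $z$ is to the left of $C$, and $0$ otherwise. The winding number about $z$ is $\ell(z-n)-\ell(z)$. It vanishes at every pole of $G$, because $n\in\Lambda$. Its sum over each residue class of $Y$ modulo $n$ telescopes to $1$. The residue of $1/(1+\ee(z))$ at a point of $Y$ is $-1/(2\pi i)$. Hence
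\begin{equation}\label{eq:folding}
 -\widehat W(\xi)=\int_C\frac{G(z+n)-G(z)}{1+\ee(z)}\,dz.
\end{equation}

\smallskip\noindent\emph{The integrand.}
Put $p=\ee(z/\omega_1)$, $q=\ee(z/\omega_2)$ and $\zeta=\ee(v/\omega_2)=\ee(\delta/2)$. By \eqref{eq:parameter-identities}, $pq=\ee(z)$ and $\ee(v/\omega_1)=-\zeta$. Since $\ee(\xi)=-1$, equation \eqref{eq:W-shift} gives
\begin{equation*}
 \frac{G(z+n)}{G(z)}-1=\frac{(q-\zeta)(p+\zeta)}{(\zeta q-1)(\zeta p+1)}-1
 =\frac{(1-\zeta^2)(1+pq)}{(\zeta q-1)(\zeta p+1)}.
\end{equation*}
By \eqref{eq:S-n}, the denominator equals $-\ee((z+v)/2)\,S(z+v)S(-z-v)$. Moreover $(\zeta^2-1)\ee(-v/2)=2\sin\pi\delta$. Therefore
\begin{equation*}
 \frac{G(z+n)-G(z)}{1+\ee(z)}
 =2\sin(\pi\delta)\,\frac{\ee\bigl((\xi-n/2)z/n\bigr)}{S(-v+z)S(-v-z)}.
\end{equation*}

\smallskip\noindent\emph{Evaluation.}
Apply \eqref{eq:ramanujan} with $\alpha=-v$ and $u=\xi-n/2$. Then \eqref{eq:folding} becomes
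\begin{equation*}
 -\widehat W(\xi)=\frac{2i\sqrt n\,\sin\pi\delta}{S(-2v)\,S(v+\xi)\,S(n+v-\xi)}
 =\frac{2i\sqrt n\,\sin\pi\delta}{S(-2v)}\,V(\xi).
\end{equation*}
The first shift in \eqref{eq:S-shifts} gives $S(-2v)=-2\sin(\pi\delta)\,S(\omega_1-2v)$. So the right side is $icV(\xi)$.
\end{proof}

\subsection{The estimates}\label{app:estimates}

Since $n\geq18$, we have $\varepsilon>15.9$ and $\delta<0.0672$. Note also that $\varepsilon\delta=1+\delta$. Put
\begin{equation*}
 S_0(x)=S(\omega_1x)=S(x\mid1,\varepsilon),\qquad\psi=(\log S_0)'\quad\text{on }(0,1+\varepsilon).
\end{equation*}
Letting $z\to0$ in the two shifts \eqref{eq:S-shifts} gives $S_0(1)/S_0(\varepsilon)=\varepsilon$. With reflection, this yields $S_0(1)=\sqrt\varepsilon$. Differentiating \eqref{eq:S-integral} gives
\begin{equation*}
 \psi(x)=\int_0^\infty\left(\frac{\cosh((2x-1-\varepsilon)t)}{\sinh t\,\sinh\varepsilon t}-\frac1{\varepsilon t^2}\right)dt.
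\end{equation*}
Thus $\psi$ is convex, symmetric about $(1+\varepsilon)/2$, and decreasing to the left of that point. Its integrals over intervals of length one are elementary:
\begin{equation}\label{eq:I}
 I(x):=\int_x^{x+1}\psi=-\log\Bigl(2\sin\frac{\pi x}\varepsilon\Bigr),\qquad
 \psi(x+\tfrac12)\leq I(x)\qquad(0<x<\varepsilon).
\end{equation}
The equality is the first shift in \eqref{eq:S-shifts}, and the inequality follows from convexity.

For an integer $0\leq j\leq(n-1)/2$, put $x_j=(j-\delta)/\omega_1$. Then $x_j<\varepsilon/2$. By \eqref{eq:parameter-identities},
\begin{equation}\label{eq:V-formula}
 V(j+\tfrac12)=\frac{S_0(x_j)}{S_0(x_j+1+\delta)}
 =2\sin\frac{\pi x_j}\varepsilon\,\exp\Bigl(-\int_{x_j+1}^{x_j+1+\delta}\psi\Bigr).
\end{equation}
Similarly, since $\sqrt{n/\varepsilon}=\omega_1$,
\begin{equation}\label{eq:c-formula}
 c=-\frac{\sqrt n}{S_0(-\delta)}=\frac{\omega_1}{2\sin(\pi\delta/\varepsilon)}\exp\Bigl(\int_{1-\delta}^1\psi\Bigr).
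\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:estimates}]
(i) By the symmetry $y\mapsto n-y$, we may take $y=j+\frac12$ with $1\leq j\leq(n-1)/2$. The minimum in the statement is then $s(j)$.

We bound the two factors in \eqref{eq:V-formula} from below. Put
\begin{equation*}
 \lambda=(1-\delta)\omega_1=1-\frac2{\varepsilon(\varepsilon-1)}\in(0.991,1).
\end{equation*}
We have $\lambda j/n\leq x_j/\varepsilon<1/2$. Monotonicity and concavity of the sine give
\begin{equation*}
 \sin(\pi x_j/\varepsilon)\geq\lambda\,s(j).
\end{equation*}
The interval of integration lies in $[x_1+1,\varepsilon-x_1]$, which is symmetric about $(1+\varepsilon)/2$. Since $0.877<x_1<1$, on this interval
\begin{equation*}
 \psi\leq\psi(x_1+1)\leq I(x_1+\tfrac12)
 \leq-\log\Bigl(2\sin\frac{1.377\pi}\varepsilon\Bigr)\leq\log\frac\varepsilon{8.5}.
\end{equation*}
Using $\log x\leq x/e$, we see that the integral is at most $(1+\delta)/(8.5e)<0.047$. The lower bound follows, because $0.991\,e^{-0.047}>0.945$.

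For the upper bound, $\log V(y)$ is minus the integral of $\psi$ over $[x_j,x_j+1+\delta]$. By convexity, the mean of $\psi$ over this interval is at least its mean over the concentric interval of length one. That mean is at least $-\log2$, by \eqref{eq:I}. Hence $V(y)\leq2^{1+\delta}<2.1$.

\smallskip
(ii) Integrate the inequality $2\psi(1+t)\leq\psi(1)+\psi(1+2t)$ over $0\leq t\leq1$. This gives
\begin{equation*}
 \psi(1)\geq I(1)+\tfrac12\bigl(I(1)-I(2)\bigr)
 \geq\log\frac\varepsilon{2\pi}+\frac12\log\Bigl(2\cos\frac\pi\varepsilon\Bigr)>\frac54.
\end{equation*}
Since $\psi$ decreases on $[1-\delta,1]$, equation \eqref{eq:c-formula} yields
\begin{equation*}
 2\pi c\geq\frac{\omega_1\varepsilon}\delta\Bigl(1+\frac54\delta\Bigr)
 =(\varepsilon+1)\Bigl(\varepsilon+\frac14\Bigr)
 =n^2-\frac{11}4n-\frac14-\frac5{4\varepsilon}-\frac1{\varepsilon^2}
 \geq n(n-2.8).
\end{equation*}

\smallskip
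(iii) Take $j=0$ in \eqref{eq:V-formula}, so that $x_0=-\delta/\omega_1$. Comparison with \eqref{eq:c-formula} gives
\begin{equation*}
 \frac{-W(\frac12)}c=\frac{\sin(\pi\delta/\varepsilon)}{\omega_1\sin(\pi\delta/(\omega_1\varepsilon))}\,
 \exp\Bigl(\int_{x_0+1}^{x_0+1+\delta}\psi-\int_{1-\delta}^1\psi\Bigr).
\end{equation*}
The first factor lies in $[\omega_1^{-1},1]$, by monotonicity and concavity of the sine. Both intervals of integration lie in $(0,\frac32]$, where $\psi$ decreases, and the first is a translate of the second to the right. So the exponent is at most zero, and $0<-W(\frac12)\leq c$.

For the lower bound, the first integral is positive, since $\psi(\frac32)\geq I(\frac32)>0$. By \eqref{eq:I}, the second is at most
\begin{equation*}
 \delta\,\psi(1-\delta)\leq\delta\,I(\tfrac12-\delta)\leq\delta\log\frac\varepsilon2\leq\frac{1+\delta}{2e}<0.2.
\end{equation*}
Hence $-W(\frac12)/c\geq e^{-0.2}/\omega_1>\frac12$.
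\end{proof}

\end{document}
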